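# Shortest Paths and BFS in External Memory at Nearly the Cost of Sorting

Claude

*Autonomous unpublished manuscript*

## Abstract

We compute exact single-source shortest paths in any directed graph with $n$ vertices, $m$ edges and polynomially bounded integer weights in $((n+m)/B)\cdot\mathrm{polylog}\,n$ expected I/Os, where $B$ is the block size. This is optimal up to the polylogarithmic factor. On sparse graphs the best published bounds, even for breadth-first search, were of order at least $n$ for directed graphs and $n/\sqrt B$ for undirected graphs. For undirected BFS we also prove the sharper bound $O(\mathrm{sort}((n+m)\log^3B))$.

Both results build on an idea of Chang, Dani, Hayes and Pettie for saving energy in radio networks. Random clusterings predict roughly when the search will reach a vertex, so the vertex need wake up only a few times.

## 1. Introduction

In the I/O model [AV], memory holds $M$ words, and one I/O moves $B$ consecutive words to or from disk. Put $N=n+m$ and
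$$\mathrm{sort}(x)=\tfrac xB\max\{1,\log_{M/B}\tfrac xB\}.$$
It is a long-standing open problem whether BFS and single-source shortest paths (SSSP) on general sparse graphs can be solved in close to $\mathrm{sort}(N)$ I/Os.

### Previous results

**Directed graphs.** BFS takes $O((n+m/B)\log(n/B)+\mathrm{sort}(m))$ I/Os [BGVW]. The algorithms of [C+] and [IJT] give other trade-offs. All of these bounds are $\Omega(n)$, so on sparse graphs they gain nothing from blocks. Cao, Fineman, Russell and Yang [CFRY] obtained $O(\mathrm{sort}(m)\log^5n)$ for topological sorting and strong components, but not for distances.

**Undirected graphs.** The best BFS bound is $O(\sqrt{nN/B}+\mathrm{sort}(N))$, due to Mehlhorn and Meyer in 2002 [MM]. Meyer and Zeh [MZ] extended it to SSSP up to a logarithmic factor.

Demaine et al. [D+] proposed the optimality of the known sparse SSSP bounds as a hardness conjecture.

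**Results in other models.** Haeupler, Jiang and Saranurak [HJS] reduce parallel directed SSSP to SSSP on topologically ordered DAGs, with overhead $m^{o(1)}$. Standard simulations should turn this into $N^{1+o(1)}/B$ I/Os. Similarly, simulating the low-energy distributed algorithms of [DH, GT] is a natural route to $\mathrm{sort}(N)\,\mathrm{polylog}\,n$ I/Os for undirected graphs. We have not seen either consequence stated. Theorem 1 goes beyond both, and for BFS Theorem 2 makes the overhead independent of $n$.

### New results

**Theorem 1.** Let $G$ be a directed graph with weights in $\{0,\dots,W\}$, and let $\ell=\lceil\log_2(nW)\rceil$. A Las Vegas algorithm computes exact distances and a shortest-path tree from a given source in expected
$$O(\mathrm{sort}(N\ell^{14}))=O\big(\tfrac NB\,\ell^{15}\big)\ \text{ I/Os.}$$

**Theorem 2.** A Las Vegas algorithm computes BFS distances and a BFS tree in an undirected graph in expected $O(\mathrm{sort}(N\log^3B))$ I/Os.

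**Corollary 3.** For directed graphs with polynomially bounded integer weights, possibly negative but with no negative cycle, SSSP takes $\tilde O(N/B)$ I/Os with high probability. All-pairs distances in sparse such graphs take $\tilde O(n^2/B)$ I/Os.

Here $\tilde O$ hides factors polylogarithmic in $n$. Both bounds in the corollary are optimal up to such factors, because of the input and output sizes. In particular, for polynomially bounded weights, the previous bounds $n$ and $n/\sqrt B$ are not optimal once $B$ exceeds a fixed power of $\log n$.

We have not optimized the exponents. We do not obtain $O(\mathrm{sort}(N))$ exactly, and we do not treat real weights or depth-first search.

### Ideas and credit

Chang, Dani, Hayes and Pettie [CDHP] advance an exact BFS wavefront while each vertex estimates its distance to the wavefront through a random clustering. Estimates at scale $\rho$ are refreshed about every $\rho$ steps, and only for nearby vertices. Even a crude estimate lets each vertex sleep almost always.

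We apply this idea with "asleep" meaning "left on disk". We use the interval-halving form of the schedule from [GT], and we build clusterings scale by scale, as in [DH] and [F+].

For directed graphs, the estimate is a distance in a DAG built from directed low-diameter decompositions, following [AHW, Fil]. This creates a circularity. Building a decomposition requires exact searches in induced subgraphs, and there the clusters of smaller scales need not have small diameter.

We break the circularity with two families of decompositions. The first supplies shortcut edges that restore small diameters inside every subgraph. The second, conditionally independent of the graph being searched, supplies the estimates. No loss accumulates across scales.

## 2. Preliminaries

Input graphs are simple. We assume $n\ge2$, $W\ge1$, $N\ge B\ge2$, and that $M/B$ is at least a sufficiently large constant. An $O(\ell)$-bit integer occupies $O(1)$ words. For a graph $K$, let $|K|$ be its number of vertices plus edges.

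Each of the following takes $O(1+\mathrm{sort}(x))$ I/Os:

- sorting $x$ records of constant size [AV];
- performing $x$ insert and extract-min operations on a priority queue [Arge];
- solving SSSP in a DAG of size $x$ with a given topological order, by time-forward processing [C+, Arge].

A *pass on $x$ words* is a constant number of scans, sorts and such DAG computations on $O(x)$ words. We use $\sum_i\mathrm{sort}(x_i)\le\mathrm{sort}(\sum_i x_i)$ freely.

Random orders and samples are generated by sorting on random $\Theta(\ell)$-bit keys. In the unlikely event of a tie we redraw the keys, so the distributions are exact.

In Sections 3–6, replace each weight $w$ by $nw+1$. Weights become positive, every new shortest path is an old shortest path, and the old distance is $\lfloor\text{new distance}/n\rfloor$. Write $d_G$ for the new distances. Fix these parameters:

- $J=O(\ell)$, such that every finite distance is less than $2^{J-1}$;
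- $T=O(\ell)$, such that $0.9^Tn<1$;
- $L=O(\ell^2)$, a power of two with $L\ge4T(1+\ln n)$;
- $\kappa=C\ell$, for a large integer constant $C$;
- $\alpha=1+64JL^2=O(\ell^5)$.

## 3. Random orderings

An *ordering* is a map $\sigma:V\to\mathbb Z$, with ties allowed. It *reverses* $(u,v)$ if $\sigma(u)>\sigma(v)$. A random ordering of level $j$ is

- *tight* if $\sigma(u)=\sigma(v)$ implies $d_G(u,v)\le2^j$;
- *smooth* if it reverses each pair $(u,v)$ with probability at most $L\,d_G(u,v)/2^j$.

For $j=0,\dots,J-1$ in turn, we construct $2\kappa$ orderings of level $j$. They are called $\gamma_{j,c}$ and $\sigma_{j,c}$, for $1\le c\le\kappa$. At level 0, each maps a vertex to its identifier, which is both tight and smooth.

### Auxiliary graphs

For $1\le j\le J$ and a partition $\mathcal P$ of $V$, let $H_j(\mathcal P)$ be the multigraph on $V$ with the following edges.

1. It has every edge of $G$ whose endpoints lie in the same part.
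2. For every $i<j$, every $c$, and every nonempty intersection of a part with a class of $\gamma_{i,c}$, it has a star on that intersection. The star joins the vertex of least identifier to each other vertex, in both directions, with length $2^i$.

No edge joins different parts. The graph has size $O(N\ell^2)$ and is built by sorting. It does not depend on the $\sigma$'s.

A *search* in $H=H_j(\mathcal P)$ receives a set $S$. It returns all vertices $v$ with $d_H(S,v)<R:=2^{j-1}$, together with their distances. A *reverse search* does the same for $d_H(v,S)$.

We first analyze the *ideal process*, in which all searches are answered correctly. Section 5 implements the searches.

### Constructing one ordering of level $j\ge1$

The procedure adapts the decompositions of [BNW, A+], using the random radius and permutation of [CKR]. Each ordering has its own independent random seed.

Start with the ordered partition $\mathcal P=(V)$ and perform $T$ rounds. In each round let $H=H_j(\mathcal P)$, and treat every part $U$ as follows.

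1. Sample $\kappa$ vertices of $U$ uniformly and independently. Call $v\in U$ *out-light* if at most $0.6\kappa$ samples $x$ satisfy $d_H(v,x)<R$. Define *in-light* in the same way using $d_H(x,v)$.
2. Choose $r$ uniformly from $\{0,\dots,R-1\}$, and a uniformly random order $y_1,\dots,y_q$ of the out-light vertices. Put $X_p=\{v:d_H(\{y_1,\dots,y_p\},v)\le r\}$, with $X_0=\emptyset$. Let $X=X_p$ for the least $p$ with $|X_p|\ge|U|/10$. If there is no such $p$, let $X=X_q$.
3. Construct $Y$ symmetrically, from the in-light vertices and distances *to* them.
4. Replace $U$ by $Y$, $U\setminus(X\cup Y)$ and $X\setminus Y$, in this order, omitting empty sets.

The resulting ordering maps each vertex to the position of its final part.

One search serves all parts simultaneously. Step 1 needs $2\kappa$ searches. Steps 2 and 3 need $O(\log n)$, by binary search on $p$ in every part. All orderings together therefore need $O(\ell^4)$ searches.

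The ideal process ends with one search from the source in $H_J(\{V\})$.

**Lemma 4.** Conditioned on any values of the lower-level $\gamma$'s, an ordering of level $j$ is smooth.

*Proof.* A reversed pair at finite distance has a reversed edge on a fixed shortest path. So it suffices to show that an edge $(u,v)$ of $G$ with weight $w$ is reversed with probability at most $Lw/2^j$.

Reversal requires a round in which $u$ and $v$ share a part and either $u\in X,\ v\notin X$, or $v\in Y,\ u\notin Y$. Condition on everything before Step 2 of a round in which they share a part.

Suppose $u\in X$ and $v\notin X$. Let $y$ be the first out-light vertex in the random order with $d_H(y,u)\le r$. Then $y$ belongs to the chosen prefix, so
$$d_H(y,u)\le r<d_H(y,v)\le d_H(y,u)+w.$$

List the out-light vertices by nondecreasing distance to $u$. For the $i$th of them to be this $y$, the radius must take one of $w$ values. That vertex must also precede, in the random order, the $i-1$ vertices listed before it. These events are independent, so the total probability is at most
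$$\sum_{i\le n}\frac{w}{iR}\le(1+\ln n)\frac wR.$$

The case of $Y$ is symmetric. Summing over rounds gives at most $2T(1+\ln n)w/R\le Lw/2^j$. ∎

**Lemma 5.** With probability at least $0.9$, all orderings are tight, and every graph $H=H_j(\mathcal P)$ satisfies the following.

- **(H1)** Every edge $(u,v)$ has length at least $d_G(u,v)$.
- **(H2)** Let $i\ge0$ and $8L2^i\le2^j$. If $u,v$ share a part and $d_G(u,v),d_G(v,u)\le2^i$, then $d_H(u,v)\le8L2^i$.

*Proof.* By Hoeffding's inequality, each sampled fraction in Step 1 differs from the true fraction by less than $0.1$, except with probability $2e^{-\kappa/50}$. There are $\mathrm{poly}(n,\ell)$ such estimates. Assume they are all accurate.

We prove tightness by induction on $j$. Tightness of the lower levels gives (H1) for $H_j$.

Consider one split. The radius-$r$ out-ball of an out-light vertex has at most $0.7|U|$ vertices, so $|X|\le0.8|U|$. Likewise $|Y|\le0.8|U|$. If $X$ or $Y$ has size at least $|U|/10$, the middle piece has size at most $0.9|U|$.

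Otherwise $X\cup Y$ contains all light vertices. For $u,v$ in the middle piece, the sets $\{x:d_H(u,x)<R\}$ and $\{x:d_H(x,v)<R\}$ then each contain more than half of $U$. They intersect, so $d_G(u,v)\le d_H(u,v)<2^j$.

Thus each piece either shrinks by a factor $0.9$ or has all its pairwise $G$-distances at most $2^j$. The latter property passes to subsets. Since $0.9^Tn<1$, every final part has it.

For (H2), fix $u,v,i$ satisfying the distance bounds, and let $2^{i'}=4L2^i$, so that $i'<j$. Given the lower levels, the orderings $\gamma_{i',c}$ are independent. By Lemma 4, each separates $u$ from $v$ with probability at most $2L2^i/2^{i'}=1/2$. So, except with probability $2^{-\kappa}$, one of them keeps $u$ and $v$ together.

In that case, for every partition in which $u,v$ share a part, a star joins them with length at most $2\cdot2^{i'}=8L2^i$. A union bound over the estimates and the triples $(u,v,i)$ completes the proof for large $C$. ∎

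## 4. Predicting which vertices will be reached soon

Fix $H=H_j(\mathcal P)$ and define
$$k=j-\log_2(8L),\qquad \rho^*=\max\{1,\ 2^j/(32L^2)\}.$$
When $\rho^*=1$ no prediction is needed. In this section assume $\rho^*>1$, so $1\le k<j$ and $\rho^*=2^k/(4L)$.

For a path $P$ in $H$, define
$$\mathrm{pen}_c(P)=\sum_{i=0}^{k-1}8L\,2^{i+1}\cdot\#\{\text{edges of }P\text{ reversed by }\sigma_{i,c}\}.$$
Call $P$ *$c$-cheap* if $\sigma_{k,c}$ reverses none of its edges and $\mathrm{pen}_c(P)\le64JL^2\,\mathrm{len}(P)$.

**Lemma 6.** With probability at least $0.8$, the conclusions of Lemma 5 hold, and every graph $H$ with $\rho^*>1$ used in the ideal process also satisfies the following.

- **(H3)** If $d_H(x,y)<\rho^*$, then some shortest $x$–$y$ path in $H$ is $c$-cheap for some $c$.

*Proof.* Fix one round of one construction, or the final search. Condition on the seeds of all the $\gamma$'s, and on the seed of the ordering under construction, if there is one. This determines $H$.

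Each $\sigma_{i,c}$ depends only on its own seed and on the $\gamma$'s. Hence the $\sigma_{i,c}$ with $i\le k<j$ remain independent, and they remain smooth by Lemma 4.

Suppose $H$ satisfies (H1), and fix a shortest $x$–$y$ path $P$ of length less than $\rho^*$. In expectation, $\sigma_{i,c}$ reverses at most $L\,\mathrm{len}(P)/2^i$ of its edges. So $\sigma_{k,c}$ reverses an edge with probability at most $1/4$, and
$$\mathbb E[\mathrm{pen}_c(P)]\le16JL^2\,\mathrm{len}(P).$$

By Markov's inequality, $P$ is $c$-cheap with probability at least $1/2$. All $\kappa$ indices fail with probability at most $2^{-\kappa}$. Take a union bound over pairs and graphs, and add the failure probability of Lemma 5. ∎

The rest of this section and Section 5 are deterministic, assuming the event of Lemma 6.

### Cells

For each $c$, order the vertices lexicographically by
$$(\text{part},\ \sigma_{k,c},\ \sigma_{k-1,c},\ \dots,\ \sigma_{0,c}).$$
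This is a total order $\prec_c$, because $\sigma_{0,c}$ is injective.

For $1\le i\le k$, an *$i$-cell* is a maximal set of vertices that share a part and agree on $\sigma_{k,c},\dots,\sigma_{i,c}$. For fixed $c$, cells are intervals of $\prec_c$, and any two are nested or disjoint. Tightness and (H2) give
$$d_H(u,v)\le8L2^i\quad\text{whenever }u,v\text{ share an }i\text{-cell}.\tag{1}$$

Before a search, we attach $O(\ell^2)$ words to each vertex. For each $c$ they record its rank in $\prec_c$ and the rank of the first vertex of each of its cells. Refining one coordinate at a time computes them in $O(\ell^2)$ passes on $n$ words.

### Instances

Fix the source set $S$ and write $d(v)=d_H(S,v)$. An *instance* $(K,a,t,\rho)$ consists of an induced subgraph $K$ of $H$, labels $a$ on $V(K)$, a power of two $\rho$, and a nonnegative multiple $t$ of $\rho$. It must satisfy:

- **(I1)** $\{v:t\le d(v)<t+\rho\}\subseteq V(K)\subseteq\{v:d(v)\ge t\}$.
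- **(I2)** $a(v)=0$ if $v\in S$. Otherwise $a(v)$ is the minimum of $d(u)+\mathrm{len}(e)$ over edges $e=(u,v)$ of $H$ with $d(u)<t$, or $\infty$ if there is no such edge.

In particular, $a(v)\ge d(v)$.

**Lemma 7 (filter).** Given an instance with $2\le\rho\le\rho^*$, one pass on $\ell^2|K|$ words finds $A\subseteq V(K)$ such that
$$\{v:t\le d(v)<t+\rho\}\ \subseteq\ A\ \subseteq\ \{v:t\le d(v)<t+\alpha\rho\}.$$

*Proof.* Add a root $z$ that precedes all vertices. Give it an edge of length $a(v)-t$ to each $v\in V(K)$ with a finite label. Call an edge $(u,v)$ of the enlarged graph *forward* if $u\prec_cv$.

For each $c$, build a graph $D_c$. Its nodes are $z$, the vertices of $K$, and a *gate* $g_Q$ for each cell $Q$ that meets $K$. Cells of different levels get different gates. The edges are as follows.

- Keep every forward edge $(u,v)$.
- For each forward edge $(u,v)$ and each cell $Q$ containing $v$ but not $u$, add $(u,g_Q)$ with the same length.
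- For each $i$-cell $Q$ and each $v\in Q\cap V(K)$, add $(g_Q,v)$ with length $8L2^i$.

Place each gate immediately before the first vertex of its cell. Since cells are intervals, this is a topological order.

The graphs $D_c$ have total size $O(\ell^2|K|)$. In one pass we build their disjoint union from the attached ranks and compute all distances $\delta_c(v)$ from the roots. Set
$$A=\{v\in V(K):\min_c\delta_c(v)<\alpha\rho\}.$$

*Right inclusion.* Put $d(z)=t$. Every kept edge $(u,v)$ of length $x$ satisfies $d(v)\le d(u)+x$. Consider a step $u\to g_Q\to v'$ arising from such an edge, where $Q$ is an $i$-cell. By (1),
$$d(v')\le d(v)+8L2^i\le d(u)+x+8L2^i.$$
Summing along a path gives $d(v)\le t+\delta_c(v)$. Also $d(v)\ge t$ by (I1).

*Left inclusion.* Let $t\le d(v)<t+\rho$. Let $x$ be the first vertex with $d(x)\ge t$ on a shortest $S$–$v$ path. Then $a(x)=d(x)$ and $d_H(x,v)=d(v)-d(x)<\rho$.

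By (H3), some shortest $x$–$v$ path $P$ is $c$-cheap for some $c$. Every vertex of $P$ has distance in $[d(x),d(v)]$, so $P$ lies in $K$.

For each non-forward edge of $P$, let $i$ be the highest level at which the orderings $\sigma_{i,c}$ distinguish its endpoints. Then $\sigma_{i,c}$ reverses the edge, so $i<k$. Mark the $(i+1)$-cell containing both endpoints.

The maximal marked cells, together with the remaining single vertices, partition $V$ into intervals. Every edge of $P$ between different intervals is forward. Hence $P$ meets each interval in at most one subpath.

Prepend the edge $(z,x)$ to $P$. For each maximal marked cell $Q$, replace the entering edge and the subpath inside $Q$ by two edges through $g_Q$, ending at the same vertex. The result is a path in $D_c$.

The replacement for an $(i+1)$-cell adds at most $8L2^{i+1}$ to the length. Charge this to an edge that marked the cell. Then
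$$\delta_c(v)\le d(v)-t+\mathrm{pen}_c(P)<\rho+64JL^2\rho=\alpha\rho.\qquad∎$$

## 5. Exact search with few wake-ups

The following procedure returns all vertices with $t\le d(v)<t+\rho$, together with their distances.

**Advance$(K,a,t,\rho)$**

1. If $\ell^2|K|\le B$, run Dijkstra's algorithm in memory from the initial labels $a$. Return the vertices whose final labels are less than $t+\rho$.
2. If $\rho=1$, return the vertices with $a(v)=t$.
3. If $\rho\le\rho^*$, compute $A$ by Lemma 7 and replace $K$ by $K[A]$.
4. Let $F_1=\text{Advance}(K,a,t,\rho/2)$.
5. Update $a$ by relaxing all edges of $K$ leaving $F_1$. Delete $F_1$ from $K$.
6. Let $F_2=\text{Advance}(K,a,t+\rho/2,\rho/2)$. Return $F_1\cup F_2$.

Arguments are passed by copying. A search is the call Advance$(H,a,0,R)$, with $a=0$ on $S$ and $a=\infty$ elsewhere.

**Lemma 8.** A search or reverse search is answered correctly in $O(\mathrm{sort}(N\ell^{10}))$ I/Os.

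*Proof. Correctness.* We use induction on $\rho$. In Step 1, every label is at least the true distance. If $t\le d(v)<t+\rho$, then, as in Lemma 7, a suffix of a shortest path to $v$ lies in $K$ and starts at a correctly labelled vertex. So Step 1 is correct.

Step 2 is correct because lengths are positive integers. Step 3 preserves (I1) and (I2) by Lemma 7. Step 4 therefore receives a valid instance and returns the correct $F_1$.

Since $K$ is induced, Step 5 relaxes every edge of $H$ from $F_1$ to the remaining vertices of $K$. So Step 6 also receives a valid instance.

*Number of wake-ups.* Fewer than $2R/\rho^*\le32L^2$ calls have $\rho\ge\rho^*$. Every other call receives only vertices that passed its parent's filter.

Fix a vertex $v$ and a value of $\rho$. Then $v$ passes the filter at time $t$ only if
$$d(v)-\alpha\rho<t\le d(v).$$
As $t$ is a multiple of $\rho$, this happens at most $\alpha$ times.

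Consequently each vertex occurs in at most $32L^2+2\alpha J=O(\ell^6)$ calls. An edge occurs only when its tail does. Summing over all calls,
$$\sum|K|=O(\ell^6|H|)=O(N\ell^8).$$

*I/Os.* A call that gets past Step 1 costs $O(\mathrm{sort}(\ell^2|K|))$, excluding its children. There is no additive term, because $\ell^2|K|>B$. A call that stops in Step 1 costs $O(1)$, which we charge to its parent. The total is $O(\mathrm{sort}(N\ell^{10}))$.

For a reverse search, reverse $H$ and negate every $\sigma_{i,c}$. This preserves the cells, inequality (1) and cheapness of paths. ∎

## 6. Proofs of Theorem 1 and Corollary 3

*Proof of Theorem 1.* Run the process of Section 3, answering searches with Advance. A search at level $j$ uses only orderings of smaller levels, which are already available.

Couple this execution with the ideal process by using the same seeds. Suppose the ideal process satisfies the event of Lemma 6. By induction over the searches, Lemma 8 shows that the two executions are identical.

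The final graph $H_J(\{V\})$ contains $G$ and satisfies (H1), so its distances equal those of $G$. All finite distances are below $2^{J-1}$, so the final search finds them all.

There are $O(\ell^4)$ searches, and they dominate the remaining sorts and scans. Hence, with constant probability, we obtain the correct distances within $O(\mathrm{sort}(N\ell^{14}))$ I/Os.

Abort any run that exceeds this budget. Otherwise, verify in one pass that the output $D:V\to\mathbb Z_{\ge0}\cup\{\infty\}$ satisfies
$$D(s)=0,\qquad D(v)=\min_{(u,v)\in E}\big(D(u)+w(u,v)\big)\quad(v\ne s),$$
where $s$ is the source. With positive weights, the true distances are the only solution. Choosing one minimizing edge for each reachable $v\neq s$ gives a shortest-path tree.

Restart after an abort or a failed check. The expected number of runs is $O(1)$. ∎

*Proof of Corollary 3.* Fischer et al. [F+] give a randomized black-box reduction from SSSP with polynomially bounded integer weights to the nonnegative case. It uses polylogarithmically many rounds of calls, on graphs of total size $\tilde O(N)$ with polynomially bounded weights. Apart from these calls it uses $\tilde O(N)$ work and polylogarithmic depth on a PRAM.

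Merge simultaneous calls using a common source and apply Theorem 1. A PRAM step on $x$ processors and $O(x)$ memory can be simulated in $O(1+\mathrm{sort}(x))$ I/Os [C+]. The total is $\tilde O(N/B)$. For all pairs, repeat from every source. ∎

## 7. Undirected BFS: proof of Theorem 2

In an undirected graph, each vertex needs only one wake-up scale. We grow a cluster around the vertex while the cluster fits in a block. We then group nearby clusters so that few random accesses are needed, in the spirit of [MM]. The clusters come from minimum random keys in balls, as in Cohen's least-element lists [Coh].

Connected components can be found in expected $O(\mathrm{sort}(N))$ I/Os [ABW]. So assume that $G$ is connected. Assume also that $2m>B$, since otherwise $G$ fits in memory.

The *volume* of a vertex set is the sum of its degrees. Put
$$b=12\lceil\log_2B\rceil,\qquad p=(2\ln B)/B.$$
Rank the $2m$ edge ends by a uniformly random permutation. The *key* of a vertex is the least rank of an edge end at that vertex. A vertex is a *center* if its key is at most $\lceil2mp\rceil$.

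### Preprocessing

We work in stages $j=0,1,\dots$. Each vertex is *active* or *retired*. At the start of stage $j$ the following invariants hold.

- Each active $v$ has a *home*: a subgraph containing all shortest paths from $v$ of length at most $2^j$. Several vertices may share a home.
- Any two vertices of a home are within distance $b2^j$ in $G$.
- The distinct homes of this stage have total size $O(bm)$. For $j\ge1$, each has volume at most $B$.
- Each retired vertex has an *anchor* vertex.

Initially all vertices are active, and the home of $v$ is the star of its incident edges.

In stage $j$, let $\Gamma_i(v)$ be the ball of radius $i2^j$ around $v$ in $G$. Treat the keys of vertices retired in earlier stages as 0. For $0\le i\le2b$ we compute a minimum-key vertex $\pi_i(v)$ of $\Gamma_i(v)$.

To do so, set $\pi_0(v)=v$. A retired vertex always chooses itself. An active $v$ chooses a vertex of minimum key among $\{\pi_{i-1}(u):u\in\Gamma_1(v)\}$. Each $i$ takes one pass on $bm$ words: copy the current values into the homes, then process each home in memory, or by scanning if it is a star.

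For each active $v$, apply the first rule that fits.

1. If $\pi_{2b}(v)$ retired in an earlier stage, retire $v$ with the same anchor.
2. If $\pi_{2b}(v)$ is a center, retire $v$ with that center as its anchor.
3. Suppose some $i\in\{2,6,\dots,b-2\}$ has $\pi_{i-2}(v)=\pi_{i+2}(v)$, and $Q=\{u:\pi_i(u)=\pi_i(v)\}$ has volume at most $B$. Then $v$ stays active, with new home $G[Q]$.
4. Otherwise retire $v$ with itself as its anchor.

We check the invariants for Rule 3. The keys in $\Gamma_{2b}(v)$ are distinct, since Rule 1 did not apply. Every $u\in\Gamma_2(v)$ satisfies
$$\Gamma_{i-2}(v)\subseteq\Gamma_i(u)\subseteq\Gamma_{i+2}(v).$$
Hence $Q\supseteq\Gamma_2(v)$, which is the ball of radius $2^{j+1}$. Any two vertices of $Q$ are within distance $2i2^j\le b2^{j+1}$. Finally, the new homes are classes of $b/4$ partitions of $V$, so their total size is $O(bm)$.

A ball of radius at least $B$ contains more than $B$ vertices or all of $G$. Its volume thus exceeds $B$. So all vertices retire within $O(b)$ stages, and preprocessing costs $O(\mathrm{sort}(b^3m))$ I/Os.

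By induction, a vertex retired in stage $j$ is within distance $2b2^j+4b2^{j-1}=4b2^j$ of its anchor.

**Lemma 9.** The expected number of distinct anchors is $O(bm/B)$.

*Proof.* There are at most $\lceil2mp\rceil=O(bm/B)$ centers. Every other anchor comes from Rule 4.

Fix $v$ and $j$. If Rule 4 applies, the fixed ball $\Gamma_{2b}(v)$ contains no center and no previously retired vertex. In particular, the $\pi_i(v)$ are determined by the original keys.

If the ball has volume greater than $B$, it contains no center with probability at most $(1-p)^B\le B^{-2}$.

Suppose instead that it has volume $q\le B$. Each candidate $Q$ lies inside it and so passes the volume test. Rule 4 therefore requires $\pi_{i-2}(v)\ne\pi_{i+2}(v)$ for all $b/4$ values of $i$.

List the ball's $q$ edge ends by distance from $v$, with a fixed rule for ties. Let $Z$ count the left-to-right minima of their ranks. Rule 4 requires $Z\ge b/4$. In a random permutation, position $h$ is a left-to-right minimum with probability $1/h$, independently for different $h$. Thus
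$$\mathbb E[2^Z]=\prod_{h\le q}(1+1/h)=q+1,$$
and $\Pr[Z\ge b/4]\le(B+1)/B^3\le2/B^2$.

Summing over $v$ and $j$ adds $O(bn/B^2)$ anchors in expectation. ∎

### Layout

A vertex retired in stage $j$ *owns* the home it had at the start of that stage, and this home has *level* $j$. Assign each owned home the anchor of one of its owners. Homes with the same level and anchor form a *group*, stored contiguously on disk. Every vertex appearing in a level-$j$ group is within distance $5b2^j$ of the group's anchor.

The *directory* of $v$ lists the address and level of every group in which $v$ appears. Store this directory, and a flag saying whether $v$ has been reported, in the group of the home that $v$ owns.

The groups have total size $O(b^2m)$, including directories, and are built by sorting. By Lemma 9, their expected number is $O(b^2m/B)$.

### The search

Let $d(v)$ be the distance from the source. To *report* $v$ with value $x$, output the pair and set the flag of $v$. Then, for each group $g$ in its directory whose level $j$ satisfies $2^j\mid x$, insert the request $(x,g,v)$ into a priority queue keyed by $x$.

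Report the source with value 0. While the queue is nonempty, let $t$ be its least key and perform *step $t$*:

1. Extract all requests with key $t$. Load each requested group once, and mark in it the occurrences of its requesting vertices.
2. For every loaded home, of level $j$, and each unreported owner $v$, compute the distance $x$ inside the home from $v$ to the marked vertices. If $x\le2^j$, report $v$ with value $t+x$.
3. Write the groups back.

**Correctness.** Regard steps without requests as empty. We claim that before step $t$, all reported values are correct and every vertex with $d(v)\le t$ has been reported. This holds for $t=0$. Assume it holds up to $t$.

At step $t$, the marked vertices of a loaded group are exactly its vertices in BFS layer $t$. An unreported owner $v$ has $d(v)>t$, so its distance in $G$ to that layer is $d(v)-t$. Its home contains all shortest paths from $v$ of length at most $2^j$. Thus $x\le2^j$ holds exactly when $d(v)-t\le2^j$, and then $x=d(v)-t$. So all new reports are correct.

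Now let $d(v)=t+1$, where $v$ owns a home of level $j$. Let $t'$ be the largest multiple of $2^j$ with $t'\le t$. Some vertex of layer $t'$ is within distance $2^j$ of $v$, and so lies in that home. It requested the group at step $t'$. Hence $v$ was reported no later than that step. This proves the claim.

**Cost.** A level-$j$ group with anchor $y$ is loaded only at multiples $t$ of $2^j$ with $|t-d(y)|\le5b2^j$. It is therefore loaded at most $10b+1$ times.

In total, the expected number of loads is $O(b^3m/B)$, and they move $O(b^3m)$ words. Each nonempty step takes one pass on the data it loads. We charge the additive $O(1)$ cost of that pass to one of its loads. The queue handles $O(b^2m)$ requests, at most one per directory entry.

The expected total is $O(\mathrm{sort}(b^3m))$ I/Os. One more pass chooses a parent in the preceding layer for each vertex other than the source. ∎

## References

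- **[A+]** V. Ashvinkumar, A. Bernstein, N. Cao, C. Grunau, B. Haeupler, Y. Jiang, D. Nanongkai, H.-H. Su. Parallel, distributed, and quantum exact single-source shortest paths with negative edge weights. ESA 2024.
- **[ABW]** J. Abello, A. Buchsbaum, J. Westbrook. A functional approach to external graph algorithms. Algorithmica, 2002.
- **[AHW]** S. Assadi, G. Hoppenworth, N. Wein. Covering approximate shortest paths with DAGs. STOC 2025.
- **[Arge]** L. Arge. The buffer tree: a technique for designing batched external data structures. Algorithmica, 2003.
- **[AV]** A. Aggarwal, J. Vitter. The input/output complexity of sorting and related problems. CACM, 1988.
- **[BGVW]** A. Buchsbaum, M. Goldwasser, S. Venkatasubramanian, J. Westbrook. On external memory graph traversal. SODA 2000.
- **[BNW]** A. Bernstein, D. Nanongkai, C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. FOCS 2022.
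- **[C+]** Y.-J. Chiang, M. Goodrich, E. Grove, R. Tamassia, D. Vengroff, J. Vitter. External-memory graph algorithms. SODA 1995.
- **[CDHP]** Y.-J. Chang, V. Dani, T. Hayes, S. Pettie. The energy complexity of BFS in radio networks. PODC 2020; arXiv:2007.09816.
- **[CFRY]** N. Cao, J. Fineman, K. Russell, E. Yang. I/O-efficient algorithms for topological sort and related problems. ACM Trans. Algorithms, 2022.
- **[CKR]** G. Călinescu, H. Karloff, Y. Rabani. Approximation algorithms for the 0-extension problem. SODA 2001.
- **[Coh]** E. Cohen. Size-estimation framework with applications to transitive closure and reachability. JCSS, 1997.
- **[D+]** E. Demaine, A. Lincoln, Q. Liu, J. Lynch, V. Vassilevska Williams. Fine-grained I/O complexity via reductions. ITCS 2018; arXiv:1711.07960.
- **[DH]** V. Dani, T. Hayes. How to wake up your neighbors: safe and nearly optimal generic energy conservation in radio networks. DISC 2022; arXiv:2205.12830.
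- **[F+]** N. Fischer, B. Haeupler, R. Latypov, A. Roeyskoe, A. Sulser. A simple parallel algorithm with near-linear work for negative-weight single-source shortest paths. arXiv:2410.20959.
- **[Fil]** A. Filtser. Stochastic embedding of digraphs into DAGs. SODA 2026.
- **[GT]** M. Ghaffari, A. Trygub. A near-optimal low-energy deterministic distributed SSSP with ramifications on congestion and APSP. PODC 2024; arXiv:2409.15470.
- **[HJS]** B. Haeupler, Y. Jiang, T. Saranurak. DAG projections: reducing distance and flow problems to DAGs. arXiv:2604.04752, 2026.
- **[IJT]** J. Iacono, R. Jacob, K. Tsakalidis. Cache-oblivious priority queues with decrease-key and applications to graph algorithms. arXiv:1903.03147.
- **[MM]** K. Mehlhorn, U. Meyer. External-memory breadth-first search with sublinear I/O. ESA 2002.
- **[MZ]** U. Meyer, N. Zeh. I/O-efficient undirected shortest paths with unbounded edge lengths. ESA 2006.
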